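\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}

\begin{document}
\title{Limit theorems for closed geodesics of a fixed length \\ on modular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the periods of a Lipschitz function over those closed geodesics on $\Gamma_0(M)\backslash\mathbb H$ which share a single length. For all lengths outside a set of polynomially small density, we compute the moment generating function with a power saving error and deduce a central limit theorem with the Berry--Esseen rate. As a corollary we prove the normal distribution conjecture of Constantinescu and Nordentoft for Maass forms, and for holomorphic forms on $\Gamma_0(M)$. Finally, for almost every real quadratic field, ordered by the fundamental unit, we evaluate the first moment of Rankin--Selberg central values over the class group characters. This answers a question of Michel for these fields.
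\end{abstract}

\section{Introduction}

\subsection{Background}
Let $G=\mathrm{SL}_2(\R)$ and $\Gamma=\mathrm{SL}_2(\Z)$. Fix $M\ge1$ and let $X=\Gamma_0(M)\backslash G$, with its invariant probability measure $\mu$. The geodesic flow is the right action of $a(y)=\mathrm{diag}(y^{1/2},y^{-1/2})$.

For an integer $t\ge3$, let $\cC(t)$ be the set of conjugacy classes of $\Gamma_0(M)$ with trace $t$. These correspond to the directed closed geodesics of length
$$\ell_t=2\log\frac{t+\sqrt{t^2-4}}2 .$$
Given $\gamma\in\cC(t)$, choose $h\in G$ with $\gamma h=ha(e^{-\ell_t})$. The \emph{period} of a function $F$ on $X$ is
$$P_F(\gamma)=\int_{e^{-\ell_t}}^1F(ha(y))\,\frac{dy}y .$$

Lengths on these surfaces have very large multiplicities: if $\cC(t)$ is non-empty then $\#\cC(t)=t^{1+o(1)}$. The \emph{content} of $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ is $u=\gcd(b,c,a-d)$, and we call the set of classes with given trace and content a \emph{packet}. When $M=1$, a packet is in bijection with the narrow class group of discriminant $(t^2-4)/u^2$ \cite{sarnak}.

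Duke's theorem \cite{duke} gives a law of large numbers for the periods in one packet. Their fluctuations have been understood only after all lengths up to some bound are pooled. Results of this type are due to Lalley \cite{lalley} and Petridis and Risager \cite{PR} for compact surfaces, to Cesaratto and Vall\'ee \cite{CV} for quadratic irrationals, and to Cantrell and Pollicott \cite{CP} for word lengths.

The fluctuations inside a packet matter because, for a cusp form $f$, they govern the central values $L(f\otimes\theta_\chi,\frac12)$ attached to class group characters $\chi$. Michel asked whether one of these values must be non-zero when the class number is large (see \cite[Question 1.1]{CN}). Constantinescu and Nordentoft \cite{CN} proved this for a positive proportion of real quadratic fields, ordered by the fundamental unit. They also proved a central limit theorem for the periods with $Y/2\le t\le Y$, counted with certain weights. They conjectured that it holds without weights, with error $O((\log Y)^{-1/2})$.

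\subsection{New results for a single length}
Fix a left invariant Riemannian metric on $G$. We call a function \emph{Lipschitz} if it is bounded and Lipschitz, and write $\|F\|$ for the sum of its supremum and its Lipschitz constant. Let $F:X\to\R^d$ be Lipschitz with $\int F\,d\mu=0$. Its covariance matrix is
\begin{equation}\label{cov}
\Sigma_{ij}=\int_{-\infty}^\infty\int_XF_i(\xi)F_j(\xi a(e^\tau))\,d\mu(\xi)\,d\tau ,
\end{equation}
where the inner integral decays exponentially in $|\tau|$ \cite{ratner}.

\begin{thm}[Moment generating function]\label{main}
There exist $\delta,z_0>0$, an analytic function $w(z)=\frac12z^{\mathsf T}\Sigma z+O(|z|^3)$ on a neighbourhood of $\{z\in\mathbb C^d:|z|\le z_0\}$, and a set of integers $\cE$ with
$$\#(\cE\cap[1,Y])=O(Y^{1-\delta}),$$
such that the following holds for $t\notin\cE$. Every class in $\cC(t)$ is primitive. If $B\subset\cC(t)$ is a union of packets and $\#B\ge t^{1-\delta}$, then
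\begin{equation}\label{qp}
\frac1{\#B}\sum_{\gamma\in B}e^{z\cdot P_F(\gamma)}=e^{w(z)\ell_t}\left(1+O(t^{-\delta})\right)
\end{equation}
uniformly for $|z|\le z_0$. One may take $B=\cC(t)$ whenever this set is non-empty.
\end{thm}

We call a set $B$ as in the theorem \emph{admissible}. Taking logarithms in \eqref{qp} and applying Cauchy's formula gives every cumulant with a power saving. We record the first two.

\begin{cor}[Mean and variance]\label{var}
For admissible $B\subset\cC(t)$,
$$\frac1{\#B}\sum_{\gamma\in B}P_F(\gamma)=O(t^{-\delta}),\qquad
\frac1{\#B}\sum_{\gamma\in B}P_F(\gamma)P_F(\gamma)^{\mathsf T}=\ell_t\Sigma+O(t^{-\delta}).$$
\end{cor}

\subsection{Central Limit Theorems}
Write $\mathcal N_\Sigma$ for the centred Gaussian measure with covariance $\Sigma$. A \emph{box} is a product of intervals.

\begin{thm}[Central Limit Theorem]\label{clt}
If $\Sigma$ is invertible then, uniformly over admissible $B\subset\cC(t)$ and boxes $R\subset\R^d$,
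$$\frac1{\#B}\#\left\{\gamma\in B:\frac{P_F(\gamma)}{\sqrt{\ell_t}}\in R\right\}=\mathcal N_\Sigma(R)+O\left(\frac1{\sqrt{\ell_t}}\right).$$
\end{thm}

The theorem applies to the lift to $X$ of a non-zero cusp form $f$ on $\Gamma_0(M)$. For a real Maass form with eigenvalue $\frac14+r^2$ we take $F=f$, and then $\Sigma$ is the number
\begin{equation}\label{maass}
\sigma_f^2=\frac{\Gamma(\frac14+\frac{ir}2)\Gamma(\frac14-\frac{ir}2)}{\Gamma(\frac34+\frac{ir}2)\Gamma(\frac34-\frac{ir}2)}\int f^2\,d\mu>0 .
\end{equation}
For a holomorphic form of even weight $k$ we take $F=(\mathrm{Re}f,\mathrm{Im}f)$, and then
\begin{equation}\label{holo}
\Sigma=\left(\frac{\sqrt\pi\,\Gamma(\frac k2)}{\Gamma(\frac{k+1}2)}\int|f|^2\,d\mu\right)\begin{pmatrix}1&0\\0&1\end{pmatrix}.
\end{equation}

\begin{cor}\label{conj}
Suppose that $\Sigma$ is invertible, and let $\cC_Y$ be the set of primitive classes with $Y/2\le t\le Y$. Then, uniformly over boxes $R$,
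$$\frac1{\#\cC_Y}\#\left\{\gamma\in\cC_Y:\frac{P_F(\gamma)}{\sqrt{2\log Y}}\in R\right\}=\mathcal N_\Sigma(R)+O\left(\frac1{\sqrt{\log Y}}\right).$$
\end{cor}

This proves the conjecture of \cite{CN} in full for Maass forms, and for holomorphic forms when the group is $\Gamma_0(M)$.\footnote{The closed formula for the variance printed in \cite{CN} differs from ours by a factor depending on $r$ or $k$. The conjecture holds with the constants \eqref{maass} and \eqref{holo}. In the holomorphic case it is stated in \cite{CN} for all Fuchsian lattices, and we do not treat the other lattices.}

We turn to $L$-functions. For a fundamental discriminant $D>0$, let $\mathrm{Cl}^+_D$ be the narrow class group, $h^+(D)$ its order, $J$ the class of $(\sqrt D)$, and $\epsilon_D>1$ the least unit of norm one. Let $f\neq0$ be a real Hecke--Maass cusp form for $\Gamma$, with sign $\epsilon(f)$. We use the formula of Waldspurger and Popa \cite{popa}, in the form recalled in \cite[(1.1)]{CN}: there is $c_f>0$ such that, for characters $\chi$ of $\mathrm{Cl}_D^+$ with $\chi(J)=\epsilon(f)$,
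\begin{equation}\label{wald}
L(f\otimes\theta_\chi,\tfrac12)=\frac{c_f}{\sqrt D}\Big|\sum_{\gamma\in \mathrm{Cl}_D^+}\chi(\gamma)P_f(\gamma)\Big|^2 .
\end{equation}
There are $\gg Y$ fundamental discriminants with $\epsilon_D\le Y$, since $t^2-4$ is squarefree for a positive proportion of $t$.

\begin{thm}[Real quadratic fields]\label{fields}
There exists $\delta'>0$ such that, for all but $O(Y^{1-\delta'})$ fundamental discriminants with $\epsilon_D\le Y$:
\begin{enumerate}
\item the packet $\mathrm{Cl}_D^+$ is admissible for $F=f$, so that it satisfies Theorem \ref{clt};
\item we have
$$\frac1{h^+(D)}\sum_{\chi(J)=\epsilon(f)}L(f\otimes\theta_\chi,\tfrac12)=2c_f\sigma_f^2L(1,\chi_D)\left(1+O(\epsilon_D^{-\delta'})\right);$$
\item the number of non-zero terms in this sum is $\gg D^{\delta'}$.
\end{enumerate}
\end{thm}

Part 2 is a real quadratic counterpart of the formula of Michel and Venkatesh for imaginary quadratic fields \cite{MV07}. Some exceptions are unavoidable here, because all the periods of an odd form vanish when $J$ is trivial. We do not know whether \eqref{qp} holds for $B=\cC(t)$ and every large $t$, and Michel's question for an individual field remains open.

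Two other results are close in spirit to ours. Kim and Lee \cite{KL} recently proved central limit theorems for fractions with a fixed denominator, which correspond to geodesics running from cusp to cusp. Their proof compares the two halves of the geodesic through modular inversion. Kontorovich and Zhang \cite{KZ} showed that almost every admissible trace occurs on a punctured Zariski dense cover of the modular surface.

Sections 2--4 contain the dynamical estimates, which are uniform in the level. Section 5 introduces Hecke correspondences. We prove Theorems \ref{main} and \ref{clt} in Section 6, and the applications in Section 7.

Let us outline the method. A complex parameter $z$ moves the leading pole of a zeta function, and the position of the pole produces a quasi-power to which Hwang's theorem applies. This scheme is taken from \cite{BV,CV,CP}. It cannot isolate a single length by itself. To do that, we use Hecke operators, which act on $\cC(t)$ and have the constants as eigenfunctions. By Cauchy--Schwarz it is then enough to show that the period of a geodesic is almost independent of the periods of its Hecke neighbours. Such a use of invariance goes back to Linnik (see \cite{ELMV}) and to Venkatesh \cite{venkatesh}. A pair of neighbours is one closed geodesic on a congruence cover, and the key step (Proposition \ref{add}) locates the pole for the pair. The quantity we estimate is positive, so we can smooth it with a wide Gaussian, and no Dolgopyat estimate is needed.

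\section{A complex generating function}

We need to work at every level $N$. Let $V_N$ be the set of subgroups $v$ of the row vectors $\Z^2$ with $\Z^2/v$ cyclic of order $N$. The group $\Gamma$ acts transitively on the right, with stabiliser $\Gamma_0(N)$. A function on $X_N=\Gamma_0(N)\backslash G$ is thus a function $H(v,h)$ on $V_N\times G$ with
$$H(v,gh)=H(vg,h)\qquad(g\in\Gamma).$$
The set $\cC_N(t)$ of classes of trace $t$ in $\Gamma_0(N)$ is the set of $\Gamma$-orbits of pairs $(\gamma,v)$ with $\mathrm{tr}\,\gamma=t$ and $v\gamma=v$. We write $\ell_0$ for the length of the underlying primitive geodesic. For a complex Lipschitz function $H$ on $X_N$, define
$$\cD_H(w)=\sum_{t\ge3}\ \sum_{\gamma\in\cC_N(t)}\ell_0(\gamma)\,e^{P_H(\gamma)-(1+w)\ell_t}.$$
All constants in Sections 2--4 are absolute. In particular, they do not depend on $N$.

\subsection{Geodesics and continued fractions}
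Let $\cA$ be the alphabet of matrices
$$g_{i,j}=\begin{pmatrix}1&0\\i&1\end{pmatrix}\begin{pmatrix}1&j\\0&1\end{pmatrix},\qquad i,j\ge1 .$$
They act on $[0,1]$ as the inverse branches $x\mapsto1/(i+1/(j+x))$ of the square of the Gauss map. Every conjugacy class of $\Gamma$ with trace at least $3$ is represented by a word in $\cA$, unique up to cyclic permutation (see \cite{series}).

A word $\alpha\in\cA^m$ has bottom row $(c,d)$ with $0\le c\le d$. On $[0,1]$ we have $\alpha'(x)=(cx+d)^{-2}\le4^{-m}$, and $\alpha'$ varies by a factor of at most $4$. Put
$$\tau_\alpha(x)=-\log\alpha'(x),\qquad\kappa_\alpha(x)=\frac c{cx+d}\in[0,1].$$
Both functions are $2$-Lipschitz. Let $x_\alpha\in[0,1]$ be the fixed point of $\alpha$, so that $\tau_\alpha(x_\alpha)=\ell_{\mathrm{tr}\,\alpha}$.

Write $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $\bar n(x)=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$. Define
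\begin{align*}
S_\tau H(x,v)&=\int_{e^{-\tau}}^1H(v,n(x)a(y))\,\frac{dy}y,\\
\Phi^H_\alpha(x,v)&=\lim_{\tau\to\infty}\left(S_{\tau+\tau_\alpha(x)}H(\alpha x,v\alpha^{-1})-S_\tau H(x,v)\right).
\end{align*}

\begin{lemma}\label{cocycle}
The limit exists, and there is $C_0\ge1$ such that:
\begin{enumerate}
\item for $\tau\ge0$, the expression under the limit is $\Phi_\alpha^H(x,v)+O(\|H\|e^{-\tau})$;
\item $\Phi^H_{\alpha\beta}(x,v)=\Phi^H_\alpha(\beta x,v\beta^{-1})+\Phi^H_\beta(x,v)$, and $\Phi_\alpha^{H-w}=\Phi_\alpha^H-w\tau_\alpha$;
\item $|\Phi_\alpha^H|\le C_0\|H\|\tau_\alpha$, and $|\Phi^H_\alpha(x,v)-\Phi^H_\alpha(x',v)|\le C_0\|H\|\,|x-x'|^{1/2}$;
\item if $v\alpha=v$, then $\Phi^H_\alpha(x_\alpha,v)=P_H(\alpha,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying out gives $n(\alpha x)a(\alpha'(x)y)=\alpha\,n(x)a(y)\bar n(-\kappa_\alpha(x)y)$. The expression under the limit therefore equals
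$$S_{\tau_\alpha(x)}H(\alpha x,v\alpha^{-1})+\int_{e^{-\tau}}^1\Big(H\big(v,n(x)a(y)\bar n(-\kappa_\alpha(x)y)\big)-H\big(v,n(x)a(y)\big)\Big)\frac{dy}y .$$
The bracket is $O(\|H\|y)$. This proves the existence of the limit, part 1, and the first bound in part 3. Part 2 follows from the definition.

The distance from $n(x)a(y)$ to $n(x')a(y)$ is $O(|x-x'|/y)$. Replacing $x$ by $x'$ therefore changes the first term by
$$\ll\|H\|\,|x-x'|\Big(1+\alpha'(x)\int_{\alpha'(x)}^1\frac{dy}{y^2}\Big)\ll\|H\|\,|x-x'| .$$
It changes the second term by $\ll\|H\|\int_0^1\min(y,|x-x'|/y)\,dy/y\ll\|H\|\,|x-x'|^{1/2}$. This proves part 3.

In part 4, the limit is that of $S_{\tau+\ell}H(x_\alpha,v)-S_\tau H(x_\alpha,v)$, where $\ell=\tau_\alpha(x_\alpha)$. It equals the period, because the ray $n(x_\alpha)a(y)$ is asymptotic to the axis of $\alpha$ as $y\to0$.
\end{proof}

The analytic information that we need is the following.

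\begin{prop}\label{cont}
There exist $\epsilon,\eta>0$ such that, with $b=\epsilon^2/10$, we have $\eta\le b/4$ and the following holds for every $N$ and every $H$ on $X_N$ with $\|H\|\le\eta$.
\begin{enumerate}
\item For $\mathrm{Re}\,w\ge b$, the sum of the moduli of the terms of $\cD_H(w)$ is $O(|V_N|)$.
\item The function $\cD_H$ extends to $|w|<2\epsilon$ in the form
$$\cD_H(w)=\frac1{w-w(H)}+\Psi(w),$$
where $\Psi$ is analytic and $\Psi=O(|V_N|)$.
\item The pole $w(H)$ is analytic in $H$, with $w(H)=O(\|H\|)$ and $|w(H)|\le b/4$.
\end{enumerate}
\end{prop}

It is clear from the definition of $\cD_H$ that $w(\overline H)=\overline{w(H)}$, and that $w(H-c)=w(H)-c$ for small constants $c$.

\section{Proof of Proposition \ref{cont}}

\subsection{Transfer operators}
Give $V=V_N$ its uniform probability measure, with expectation $\E_v$ and $L^2$ norm $|\cdot|$. Let $\cB$ be the space of $\frac12$-H\"older maps $f:[0,1]\to L^2(V)$. Its norm is $|f|_\infty+[f]$, where $[f]$ is the H\"older constant. We use congruence transfer operators of the type introduced in \cite{BGS}:
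$$\cL_Hf(x,v)=\sum_{g\in\cA}g'(x)e^{\Phi_g^H(x,v)}f(gx,vg^{-1}).$$
By Lemma \ref{cocycle}, $\cL_H^m$ is given by the same formula with the sum taken over $\cA^m$. The term indexed by $g_{i,j}$ has norm $O((ij)^{-3/2})$ when $C_0\|H\|\le\frac14$. So $H\mapsto\cL_H$ is analytic and bounded on this ball.

\begin{lemma}\label{gap}
There is $\rho_0<1$ such that $\cL_0^m=\Pi_0+O(\rho_0^m)$ on $\cB$, where
$$\Pi_0f(x)=\frac1{(1+x)\log2}\,\E_v\int_0^1f(x',v)\,dx' .$$
\end{lemma}

\begin{proof}
For functions independent of $v$, this is the classical spectral gap of the Gauss map. It remains to treat the invariant subspace on which $\E_vf=0$. Conjugating by $1/(1+x)$ turns $\cL_0^m$ into
$$\mathcal Q^mf(x,v)=\sum_{\alpha\in\cA^m}p_\alpha(x)f(\alpha x,v\alpha^{-1}),$$
where $p_\alpha>0$, $\sum_\alpha p_\alpha=1$, and the functions $\log p_\alpha$ are uniformly Lipschitz. Hence
\begin{equation}\label{ly}
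[\mathcal Q^mf]\le2^{-m}[f]+C_1|f|_\infty .
\end{equation}

Let $S=\{g_{1,1},g_{2,1},g_{1,2}\}$. The elements $g_{1,1}g^{-1}$, for $g\in S$, generate $\Gamma$. By Selberg's theorem, $\Gamma$ has property $(\tau)$ with respect to congruence subgroups \cite{lubotzky}. So there is $\kappa_0>0$ such that $|\sum_{g\in S}\phi(\,\cdot\,g^{-1})|\le(3-\kappa_0)|\phi|$ for all $N$ and all $\phi\in L^2(V_N)$ of mean zero.

Fix $\beta\in\cA^{m-1}$, and let $c_m>0$ be a lower bound for the three functions $p_{\beta g}$, $g\in S$. Take $\phi(v)=f(\beta0,v\beta^{-1})$. Since $|f(\beta gx)-f(\beta0)|\le2^{1-m}[f]$, we find that
\begin{equation}\label{sup}
|\mathcal Q^mf|_\infty\le(1-c_m\kappa_0)|f|_\infty+6c_m2^{-m}[f].
\end{equation}
Fix $m$ with $2^{-m}(1+12C_1/\kappa_0)\le\frac12$. By \eqref{ly} and \eqref{sup}, $\mathcal Q^m$ contracts the norm $|f|_\infty+\frac{c_m\kappa_0}{2C_1}[f]$ by the factor $\max(\frac12,1-\frac12c_m\kappa_0)$.
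\end{proof}

Lemma \ref{gap} bounds the resolvent of $\cL_0$ uniformly in $N$, so perturbation theory applies with absolute constants. We obtain $\frac34<\rho<1$ and $\epsilon>0$ such that, for $\|H\|\le10\epsilon$,
\begin{equation}\label{pert}
\cL_H^m=\lambda(H)^m\Pi_H+O(\rho^m),\qquad|\lambda(H)-1|+\|\Pi_H-\Pi_0\|=O(\|H\|).
\end{equation}
Here $\lambda(H)$ is a simple eigenvalue with $|\lambda(H)|>\rho$, $\Pi_H$ is its spectral projection, and both are analytic in $H$.

For constants $w$, the eigenvalue $\lambda(-w)$ does not depend on $N$. Its derivative at $0$ is $-\chi$, where $\chi>0$ is the Lyapunov exponent of the square of the Gauss map. By decreasing $\epsilon$ we may assume that $10C_0\epsilon\le\frac1{10}$, that
\begin{equation}\label{sum}
\sum_{\alpha\in\cA^k}\sup(\alpha')^{1-10C_0\epsilon}=O((4/3)^k),
\end{equation}
and that $|\partial_w\lambda(H-w)+\chi|\le\chi/2$ for $\|H\|\le\epsilon$ and $|w|\le4\epsilon$. If $\eta$ is small and $\|H\|\le\eta$, then $\lambda(H-w)=1$ has a unique solution $w(H)$ in this disc. It satisfies part 3 of the proposition, and
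\begin{equation}\label{bilip}
|1-\lambda(H-w)|\asymp|w-w(H)|\qquad(|w|\le4\epsilon).
\end{equation}

\subsection{Sums over periodic points}
Put
$$Z_m(H)=\sum_{\alpha\in\cA^m}\ \sum_{v\alpha=v}\alpha'(x_\alpha)e^{P_H(\alpha,v)}.$$
We follow Ruelle's telescoping argument \cite{ruelle}, keeping track of the level.

\begin{lemma}\label{trace}
For $\|H\|\le10\epsilon$ we have $Z_m(H)=\lambda(H)^m+O(|V|\rho^m)$.
\end{lemma}

\begin{proof}
We drop $H$ from the notation. For a word $\alpha$, possibly empty, and $v\in V$, define
$$e_{\alpha,v}(x,v')=\mathbf 1_{v'=v\alpha}\,\alpha'(x)e^{\Phi_\alpha(x,v')}.$$
Then $\cL e_{\alpha,v}=\sum_ge_{\alpha g,v}$ and $Z_m=\sum_{\alpha\in\cA^m,v}e_{\alpha,v}(x_\alpha,v)$. By Lemma \ref{cocycle} and \eqref{sum},
$$\sum_{\alpha\in\cA^k,v}\|e_{\alpha,v}\|\ll|V|^{1/2}(4/3)^k .$$
Evaluation at a point of $V$ has norm $|V|^{1/2}$ on $L^2(V)$.

Let $y_\alpha=\alpha0$, and let $\alpha^-$ be $\alpha$ with its last letter removed. For an operator $R$ on $\cB$, put $\Delta_0(R)=\sum_v(Re_{\emptyset,v})(0,v)$ and
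$$\Delta_k(R)=\sum_{\alpha\in\cA^k,v}\big((Re_{\alpha,v})(y_\alpha,v)-(Re_{\alpha,v})(y_{\alpha^-},v)\big).$$
Since $|y_\alpha-y_{\alpha^-}|\le4^{1-k}$, we have $\Delta_k(R)\ll|V|\,\|R\|(2/3)^k$. Telescoping gives
$$\Theta(R):=\sum_{\alpha\in\cA^m,v}(Re_{\alpha,v})(y_\alpha,v)=\sum_{k=0}^m\Delta_k(R\cL^{m-k}).$$
By \eqref{pert}, $\Theta(1-\Pi)=O(|V|\rho^m)$. Also $Z_m=\Theta(1)+O(|V|(2/3)^m)$, because $|x_\alpha-y_\alpha|\le4^{-m}$.

Finally, write $\Pi=\nu(\cdot)h$ with $\nu(h)=1$ and $\|\nu\|,\|h\|\ll1$. Then
$$\Theta(\Pi)=\nu\Big(\sum_{\alpha,v}h(y_\alpha,v)e_{\alpha,v}\Big),\qquad\lambda^m=\nu(\cL^mh)=\nu\Big(\sum_{\alpha,v}h(\alpha\,\cdot,v)e_{\alpha,v}\Big).$$
The function $x\mapsto h(\alpha x,v)-h(y_\alpha,v)$ has H\"older norm $O(|V|^{1/2}2^{-m})$. So these two quantities differ by $O(|V|(2/3)^m)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cont}]
Let $\gamma_0$ be primitive in $\Gamma$. The classes of level $N$ lying above $\gamma_0^k$ correspond to the orbits of $\gamma_0$ on the fixed points of $\gamma_0^k$ in $V$. An orbit of size $j$ has $\ell_0=j\,\ell_{\mathrm{tr}\,\gamma_0}$. Part 1 now follows from the prime geodesic theorem for $\Gamma$ and the bound $|P_H|\le\frac b4\ell_t$.

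If $\gamma_0^k$ has $m$ letters, its class is represented by $m/k$ words. Hence, for $\mathrm{Re}\,w>b$,
$$\cD_H(w)=-\partial_w\sum_{m\ge1}\frac{Z_m(H-w)}m .$$
Where also $|w|<4\epsilon$, Lemma \ref{trace} shows that the series is $-\log(1-\lambda(H-w))$ plus a function which is analytic and $O(|V|)$ on the whole disc $|w|<4\epsilon$. Part 2 follows from \eqref{bilip} and Cauchy's estimate.
\end{proof}

\section{Smoothed asymptotic formulae}

\subsection{A Gaussian Perron formula}
For $T\ge1$, let $\psi_T(\tau)=(2\pi T)^{-1/2}e^{-(\tau-T)^2/2T}$.

\begin{lemma}\label{perron}
Let $\omega$ be a locally finite complex measure on $[0,\infty)$ with $\int e^{-b\tau}d|\omega|\le B_0$. Suppose that its Laplace transform $\widehat\omega$ extends analytically to $|w|<2\epsilon$, apart from at most a simple pole with residue $r$ at a point $w_0$, where $|w_0|\le b/4$. Suppose that $|\widehat\omega|\le B_0$ on the boundary of the rectangle $|\mathrm{Re}\,w|\le b$, $|\mathrm{Im}\,w|\le\epsilon$. Then
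$$\int\psi_T\,d\omega=r\,e^{T(w_0+w_0^2/2)}+O(B_0e^{-bT/2}).$$
\end{lemma}

\begin{proof}
By Fourier inversion, the integral equals
$$\frac1{2\pi i}\int_{\mathrm{Re}\,w=b}\widehat\omega(w)e^{T(w+w^2/2)}\,dw .$$
Replace the right side of the rectangle by its other three sides, which picks up the residue. On the left side we have $\mathrm{Re}(w+w^2/2)\le-b/2$. On the rest of the new contour we have $(\mathrm{Im}\,w)^2\ge10b$, and so $\mathrm{Re}(w+w^2/2)\le-b-\frac14(\mathrm{Im}\,w)^2$.
\end{proof}

Combining this with Proposition \ref{cont} gives, for $\|H\|\le\eta$,
\begin{equation}\label{count}
\sum_{t\ge3}e^{-\ell_t}\psi_T(\ell_t)\sum_{\gamma\in\cC_N(t)}\ell_0(\gamma)e^{P_H(\gamma)}=e^{T(w(H)+w(H)^2/2)}+O(|V_N|e^{-bT/2}).
\end{equation}

\subsection{Averages over geodesic rays}
The same pole controls the averages
$$U_\tau^H(f)=\E_v\int_0^1f(x,v)e^{S_\tau H(x,v)}\,dx .$$
The intervals $\alpha(0,1)$, for $\alpha\in\cA^m$, partition $[0,1]$ up to a countable set. Given a second function $H'$ on $X_N$, we may therefore define $f_0=1$ and
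$$f_m(\alpha x,v\alpha^{-1})=e^{\Phi_\alpha^{H'}(x,v)}\qquad(\alpha\in\cA^m).$$

\begin{lemma}\label{rays}
For $\|H\|\le\eta$ there is a linear functional $\nu_H$ on $\cB$, analytic in $H$ and of norm $O(1)$, with $\nu_0(1)=1$ and the following property. There is $C_2>1$ such that, for $\|H'\|\le\eta$ and $m\ge0$, we have $\E_v\int|f_m|\,dx\le C_2^m$ and
$$\int_0^\infty\psi_T(\tau)U^H_\tau(f_m)\,d\tau=\nu_H\big(\cL^m_{H+H'-w(H)}1\big)\,e^{T(w(H)+w(H)^2/2)}+O(C_2^me^{-bT/2}).$$
\end{lemma}

\begin{proof}
Let $\widehat U(w,f)=\int_0^\infty e^{-w\tau}U^H_\tau(f)\,d\tau$, for $\mathrm{Re}\,w>b/4$ and $|w|<4\epsilon$. On each interval $\alpha(0,1)$, substitute $(\alpha x,v\alpha^{-1})$ for $(x,v)$, and split the integral over $\tau$ at $\tau_\alpha(x)$. By Lemma \ref{cocycle}, the exponential factor at time $\tau_\alpha(x)+\tau$ is
$$e^{\Phi_\alpha^{H-w}(x,v)}\,e^{-w\tau+S_\tau H(x,v)}\,(1+O(e^{-\tau})),$$
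where the last factor does not depend on $w$. For $f\in\cB$ or $f=f_m$, this gives
\begin{equation}\label{renew}
\widehat U(w,f)=\widehat U(w,\cL_{H-w}^mf)+E_m(w,f).
\end{equation}
The term $E_m$ collects the times before $\tau_\alpha(x)$ and the errors $O(e^{-\tau})$. It is analytic in $H$ and in the whole disc $|w|<4\epsilon$, and
$$E_m(w,f)\ll\sum_{\alpha\in\cA^m}\int_0^1\alpha'(x)^{9/10}\,\E_v|f(\alpha x,v)|\,dx .$$

In particular, $E_1(w,\cdot)$ is a bounded functional on $\cB$. For $f\in\cB$, the case $m=1$ of \eqref{renew} gives
$$\widehat U(w,f)=E_1\big(w,(1-\cL_{H-w})^{-1}f\big).$$
By \eqref{pert} and \eqref{bilip}, the right side is meromorphic on the disc and is $O(\|f\|/|w-w(H)|)$. Let $\nu_H(f)$ be its residue at $w(H)$. For $H=0$ we have $\widehat U(w,1)=1/w$, so $\nu_0(1)=1$.

Now take $f=f_m$. Then $\cL^m_{H-w}f_m=\cL^m_{H+H'-w}1$, which lies in $\cB$. Also $|f_m(\alpha x,v)|\le\alpha'(x)^{-1/10}$ and $\sum_g\sup(g')^{4/5}<\infty$. So the norm of $\cL^m_{H-w}f_m$, the integral of $|f_m|$, and $E_m(w,f_m)$ grow at most exponentially in $m$. We conclude from \eqref{renew} and Lemma \ref{perron}.
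\end{proof}

\section{Hecke correspondences}
From now on, implied constants may depend on $M$ and $F$. Let $q$ be squarefree and coprime to $M$, so that $V_{Mq}=V_M\times V_q$. A point of $X_{Mq}$ is a triple $(L,L',L'')$, where $L\subset\R^2$ is a unimodular lattice and $L/L'$, $L/L''$ are cyclic of orders $M$, $q$. Define
$$\pi_1(L,L',L'')=(L,L'),\qquad\iota(L,L',L'')=q^{-1/2}(L'',L'\cap L'',qL),$$
and $\pi_2=\pi_1\circ\iota$. The map $\iota$ is an involution of $X_{Mq}$. The maps $\pi_1,\pi_2:X_{Mq}\to X$ are $G$-equivariant coverings, so $\|H\circ\pi_i\|\le\|H\|$.

\subsection{Hecke operators on closed geodesics}
Let $X_N[t]$ be the set of points of $X_N$ fixed by $a(e^{\ell_t})$. It is a union of circles, with one circle of length $\ell_0(\gamma)$ for each $\gamma\in\cC_N(t)$. We regard functions on $\cC(t)$ as locally constant functions on $X[t]$, and put
$$\langle f,f'\rangle_t=\sum_{\gamma\in\cC(t)}\ell_0(\gamma)f(\gamma)\overline{f'(\gamma)},\qquad T_qf(\xi)=\sum_{\xi'\in X_{Mq}[t],\ \pi_1\xi'=\xi}f(\pi_2\xi').$$
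If $\xi$ lies on $\gamma$, the last sum runs over the $\gamma$-invariant sublattices of index $q$. Integration along the circles gives
\begin{equation}\label{pair}
\langle T_qf,f'\rangle_t=\sum_{\gamma\in\cC_{Mq}(t)}\ell_0(\gamma)f(\pi_2\gamma)\overline{f'(\pi_1\gamma)}.
\end{equation}

\begin{lemma}\label{hecke}
Let $p,p'\nmid2M$ be distinct primes.
\begin{enumerate}
\item The operator $T_p$ is self-adjoint, and $T_pT_{p'}=T_{pp'}$.
\item We always have $T_p1\le p+1$. If $t\not\equiv\pm2\pmod{p^2}$ and $f$ is constant on packets, then $T_pf=\big(1+\big(\frac{t^2-4}p\big)\big)f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from \eqref{pair}, the involution $\iota$, and the Chinese remainder theorem. There are $p+1$ sublattices of index $p$. The content $u$ satisfies $u^2\mid t^2-4$, so under the hypothesis of part 2 no class of trace $t$ has content divisible by $p$. Thus $\gamma$ is not scalar modulo $p$, and it has exactly $1+\big(\frac{t^2-4}p\big)$ invariant lines. Passing to a sublattice of index $p$ does not alter the content at the other primes, so it preserves the packet.
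\end{proof}

\subsection{The pole for a pair of functions}
For a small function $H$ on $X$ we have
\begin{equation}\label{same}
w(H\circ\pi_1)=w(H\circ\pi_2)=w(H).
\end{equation}
Indeed, $\cL_{H\circ\pi_1}$ restricts to $\cL_H$ on the functions independent of the coordinate in $V_q$, and $\iota$ shows that $\cD_{H\circ\pi_1}=\cD_{H\circ\pi_2}$. Put
$$\varphi_\tau(\xi)=\exp\int_{e^{-\tau}}^1H(\xi a(y))\,\frac{dy}y,\qquad I_\tau(H)=\int_X\varphi_\tau\,d\mu .$$

\begin{lemma}\label{equi}
Let $\|H\|\le\eta$, and let $f$ be an integrable function on $[0,1]\times V_{Mq}$ which is independent of the coordinate in $V_q$. Then
$$U_\tau^{H\circ\pi_2}(f)=I_\tau(H)\,\E_v\!\int f\,dx+O\Big(q^{-1/15}e^{2\tau}\,\E_v\!\int|f|\,dx\Big).$$
\end{lemma}

\begin{proof}
Let $\mathcal T\varphi(\xi)$ be the mean of $\varphi\circ\pi_2$ over the whole fibre $\pi_1^{-1}(\xi)$. This is the usual normalised Hecke operator on $L^2(X)$. By the known bounds towards the Ramanujan conjecture, its norm on functions of mean zero is $O(q^{-1/5})$ (see \cite{COU}). It does not increase Lipschitz constants. For $\xi$ in a fixed compact set, averaging over the ball of radius $r=q^{-2/25}$ about $\xi$ gives
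$$\mathcal T\varphi(\xi)-\int\varphi\,d\mu\ll(r+r^{-3/2}q^{-1/5})\|\varphi\|\ll q^{-1/15}\|\varphi\| .$$
The mean of $e^{S_\tau(H\circ\pi_2)}$ over $V_q$ is $\mathcal T\varphi_\tau(v,n(x))$, with $v\in V_M$ and $x\in[0,1]$. These points lie in a compact set, and $\|\varphi_\tau\|\ll e^{2\tau}$.
\end{proof}

The next result expresses the near independence of the periods of neighbouring geodesics.

\begin{prop}\label{add}
There exist $0<\eta_1\le\eta/2$ and $c>0$ with the following property. If $H_1,H_2$ are functions on $X$ with $\|H_i\|\le\eta_1$ and $w(H_i)=0$, then
$$w(H_1\circ\pi_1+H_2\circ\pi_2)=O(q^{-c}).$$
\end{prop}

\begin{proof}
We may assume that $q$ is large. We use Lemma \ref{rays} at level $Mq$, with $H=H_2\circ\pi_2$ and $H'=H_1\circ\pi_1$. By \eqref{same}, $w(H)=0$. The function $f_m$ is independent of the coordinate in $V_q$, so Lemma \ref{equi}, applied to $f_m$ and to $1$, gives
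$$U_\tau^H(f_m)=U_\tau^H(1)\,\E_v\!\int f_m\,dx+O(C_2^mq^{-1/15}e^{2\tau}).$$
Since $\lambda(H_1)=1$, we have
$$\E_v\!\int f_m\,dx=\E_v\!\int\cL_{H_1}^m1\,dx=B_1+O(\rho^m),\qquad B_1=\E_v\!\int\Pi_{H_1}1\,dx .$$
Integrate against $\psi_T$, and apply Lemma \ref{rays} to both $f_m$ and $f_0$. Write $\lambda=\lambda(H+H')$ and $B_2=\nu_H(\Pi_{H+H'}1)$. Using \eqref{pert}, we obtain
$$B_2\lambda^m=\nu_H(1)B_1+O\big(\rho^m+C_2^m(e^{-bT/2}+q^{-1/15}e^{4T})\big).$$
Here $\nu_H(1)B_1=1+O(\eta_1)$, which has modulus at least $\frac12$ if $\eta_1$ is small.

Take $T=\frac1{100}\log q$ and $m_0=\lfloor c_0\log q\rfloor$, with $c_0>0$ small. For both $m=m_0$ and $m=m_0+1$ the error is $O(q^{-c})$, for some $c>0$. Dividing the two formulae gives $\lambda=1+O(q^{-c})$. The result follows from \eqref{bilip} with $w=0$.
\end{proof}

\section{Asymptotic results}

We first record the size of $\cC(t)$. Throughout, $\vartheta>0$ is arbitrarily small.

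\begin{lemma}\label{size}
We have $\#\cC(t)\ll\langle1,1\rangle_t\ll t^{1+\vartheta}$. If $\cC(t)\neq\emptyset$, then $\#\cC(t)\gg t^{1-\vartheta}$.
\end{lemma}

\begin{proof}
For every non-square discriminant $D>0$, the class number formula and Siegel's theorem give
\begin{equation}\label{siegel}
h^+(D)\log\epsilon_D=\sqrt D\,L(1,\chi_D)=D^{1/2+o(1)}.
\end{equation}
Summing over $D=(t^2-4)/u^2$ proves the upper bound for $M=1$. Passing to level $M$ loses a factor of at most $|V_M|$.

If $\cC(t)\ne\emptyset$, then $x^2-tx+1$ has a root modulo $M$. Let $\gamma\in\Gamma$ have trace $t$ and content $1$. It is not scalar modulo any prime, so it makes $(\Z/M)^2$ isomorphic to the module $(\Z/M)[x]/(x^2-tx+1)$. The root gives a cyclic quotient of order $M$, and so $\gamma$ fixes a point of $V_M$. Hence $\#\cC(t)\ge h^+(t^2-4)\gg t^{1-\vartheta}$.
\end{proof}

\subsection{A mean square estimate}
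For small $z\in\mathbb C^d$, define
$$w(z)=w(z\cdot F),\qquad H_z=z\cdot F-w(z),\qquad W_z(\gamma)=e^{P_{H_z}(\gamma)}-1 .$$
Then $w(H_z)=0$, and \eqref{qp} says that the mean of $W_z$ over $B$ is $O(t^{-\delta})$.

Let $Y$ be large, and put $T=2\log Y$ and $P=e^{bT/8}=Y^{b/4}$. Let $\cP$ be the set of primes in $[P,2P]$, let $K=\#\cP\asymp P/\log P$, and let $A=\sum_{p\in\cP}T_p$. We write
$$[f,f']=\sum_{t\ge3}e^{-\ell_t}\psi_T(\ell_t)\langle f,f'\rangle_t .$$

\begin{lemma}\label{square}
There exist $z_0,c_1>0$ such that $[AW_z,AW_z]\ll K^2Y^{-c_1}$, uniformly for $|z|\le2z_0$.
\end{lemma}

\begin{proof}
Choose $z_0$ so that $\|H_z\|\le\eta_1$. By Lemma \ref{hecke},
$$[AW_z,AW_z]=\sum_{p\ne p'}[T_{pp'}W_z,W_z]+\sum_p[T_pW_z,T_pW_z].$$

Let $q=pp'$. By \eqref{pair}, $[T_qW_z,W_z]$ is a combination of four sums \eqref{count} at level $Mq$, with signs $+,-,-,+$. The functions involved are $H_1\circ\pi_1+H_2\circ\pi_2$, where $H_1\in\{\overline{H_z},0\}$ and $H_2\in\{H_z,0\}$. By Proposition \ref{add}, each sum is
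$$1+O(Tq^{-c}+qe^{-bT/2}).$$
The main terms cancel. Since $q\asymp e^{bT/4}$, what remains is bounded by a negative power of $Y$.

For the diagonal terms we use $|W_z|\le2e^{\|H_z\|\ell_t}$ and Lemma \ref{size}. Let $d_p(t)=\max T_p1$. Then $d_p(t)\le2$ unless $t\equiv\pm2\pmod{p^2}$, and always $d_p(t)\le p+1$. Put $s=\vartheta+2\|H_z\|$. Since $\psi_T(\tau)e^{s\tau}\le e^{2sT}$ and $e^{\ell_t}\asymp t^2$,
$$[T_pW_z,T_pW_z]\ll e^{2sT}\sum_{t\ge3}\frac{d_p(t)^2}{t^{1+\vartheta}}\ll e^{2sT}.$$
This is $O(P^{1/2})$ if $\vartheta$ and $z_0$ are small enough. The diagonal then contributes $O(KP^{1/2})$, which is acceptable.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Put $d(t)=\sum_{p\in\cP}\big(1+\big(\frac{t^2-4}p\big)\big)$. We call $t\in[Y,2Y]$ \emph{regular} if the following three conditions hold:
\begin{enumerate}
\item every class in $\cC(t)$ is primitive;
\item $t\not\equiv\pm2\pmod{p^2}$ for all $p\in\cP$; and
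\item $d(t)\ge K/2$.
\end{enumerate}

\begin{lemma}\label{regular}
All but $O(Y/K)$ integers in $[Y,2Y]$ are regular.
\end{lemma}

\begin{proof}
A proper root of a class of trace at most $2Y$ has trace $O(Y^{1/2})$. So the first condition removes $O(Y^{1/2})$ values of $t$. The second removes $O(KY/P^2)$ values. For the third, recall that $\sum_{t\bmod p}\big(\frac{t^2-4}p\big)=-1$. Splitting $[Y,2Y]$ into complete periods modulo $pp'$, and using $P^4\le Y$, we find
$$\sum_{Y\le t\le2Y}(d(t)-K)^2\ll YK+K^2(Y/P^2+P^2)\ll YK .$$
We conclude by Chebyshev's inequality.
\end{proof}

Let $Q_t$ be the orthogonal projection onto the functions on $\cC(t)$ which are constant on packets. For regular $t$, Lemma \ref{hecke} gives $AQ_t=d(t)Q_t$. Taking adjoints gives $Q_tA=d(t)Q_t$, and so
$$\|Q_tW_z\|_t\le\frac2K\|AW_z\|_t .$$
On $[Y,2Y]$ we have $e^{-\ell_t}\psi_T(\ell_t)\gg Y^{-2}T^{-1/2}$. Every term of $[AW_z,AW_z]$ is non-negative, so Lemma \ref{square} gives
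$$\sum_{t\text{ regular}}\|Q_tW_z\|_t^2\ll Y^{2-c_1/2}\qquad(|z|\le2z_0).$$
The vector $Q_tW_z$ is analytic in $z$. Integrating over $|z|\le2z_0$ and using the mean value inequality, we obtain
$$\sum_{t\text{ regular}}\ \sup_{|z|\le z_0}\|Q_tW_z\|_t^2\ll Y^{2-c_1/2}.$$

Put $\delta=\frac18\min(b,c_1)$, and let $Y$ run over the large powers of $2$. Let $\cE$ consist of the $t\in[Y,2Y]$ which are not regular, or for which the supremum exceeds $t^{1-3\delta}$, together with all small $t$. By the last bound and Lemma \ref{regular}, $\#(\cE\cap[1,Y])=O(Y^{1-\delta})$.

Let $t\notin\cE$, and let $B$ be a union of packets with $\#B\ge t^{1-\delta}$. All the weights $\ell_0(\gamma)$ equal $\ell_t$. By Cauchy--Schwarz,
$$\Big|\frac1{\#B}\sum_{\gamma\in B}W_z(\gamma)\Big|=\frac{|\langle Q_tW_z,\mathbf 1_B\rangle_t|}{\ell_t\,\#B}\le\frac{\|Q_tW_z\|_t}{(\ell_t\,\#B)^{1/2}}\le t^{-\delta}.$$
This is \eqref{qp}. Lemma \ref{size} allows the choice $B=\cC(t)$. To finish the proof we must identify the first two derivatives of $w$.

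\subsection{Computing constants}
By polarisation we may assume that $d=1$. Apply Lemma \ref{rays} with $m=0$ and $H=zF\circ\pi_2$, and let $q\to\infty$ through primes. By Montel's theorem, $\nu_H(1)$ converges along a subsequence to an analytic function $c(z)$ with $c(0)=1$. Lemma \ref{equi} and \eqref{same} then give
$$\int_0^\infty\psi_T(\tau)I_\tau(zF)\,d\tau=c(z)e^{T(w(z)+w(z)^2/2)}+O(e^{-bT/2})$$
for all small $z$. By Cauchy's formula we may differentiate this at $z=0$.

Since $\int F\,d\mu=0$, the first derivative gives $c'(0)+Tw'(0)=o(1)$ as $T\to\infty$. Hence $w'(0)=0$. By exponential mixing, the second derivative of $I_\tau(zF)$ at $0$ is $\Sigma\tau+O(1)$. It follows that $\Sigma T=w''(0)T+O(1)$, and so $w''(0)=\Sigma$. This completes the proof of Theorem \ref{main}.

For cusp forms, \eqref{cov} is the integral of a standard matrix coefficient. For a Maass form, the normalised coefficient is the Legendre function $P_{-1/2+ir}(\cosh\tau)$. Its integral is the ratio of Gamma functions in \eqref{maass} (compare \cite{LS}). For a holomorphic form, the normalised coefficient is $\cosh(\tau/2)^{-k}$, with integral $2\sqrt\pi\,\Gamma(\frac k2)/\Gamma(\frac{k+1}2)$. The functions $f$ and $\overline f$ generate inequivalent irreducible representations, so all their cross correlations vanish. This gives \eqref{holo}.

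\subsection{The Quasi-Power Theorem}
We use the following result, due to Hwang \cite{hwang} for $d=1$ and to Heuberger and Kropf \cite{HK} in general.

\begin{lemma}
Let $\Omega_j$ be random vectors in $\R^d$ such that
$$\E\,e^{z\cdot\Omega_j}=e^{\phi_jw(z)}(1+O(\kappa_j^{-1}))$$
uniformly in a complex neighbourhood of $0$, where $\phi_j,\kappa_j\to\infty$. Suppose that $w$ is analytic, that $\nabla w(0)=0$, and that its Hessian $\Sigma$ at $0$ is invertible. Then the distribution function of $\Omega_j/\sqrt{\phi_j}$ differs from that of $\mathcal N_\Sigma$ by $O(\phi_j^{-1/2}+\kappa_j^{-1})$, uniformly.
\end{lemma}

List the admissible sets in order of increasing $t$, and let $\Omega_j$ be the period of a uniformly chosen element of the $j$th set. By Theorem \ref{main}, the lemma applies with $\phi_j=\ell_t$ and $\kappa_j=t^\delta$. This proves Theorem \ref{clt}.

\section{Ordering by length and by fundamental unit}

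\begin{proof}[Proof of Corollary \ref{conj}]
If $t\equiv2\pmod M$, then $\cC(t)$ contains the class of $\left(\begin{smallmatrix}t-1&1\\t-2&1\end{smallmatrix}\right)$. So Lemma \ref{size} gives $\#\cC_Y\gg Y^{2-\vartheta}$, while the traces in $\cE$ contribute $O(Y^{2-\delta+\vartheta})$ classes. The remaining classes form a disjoint union of admissible sets $\cC(t)$, and we apply Theorem \ref{clt} to each of them. Since $\ell_t=2\log Y+O(1)$, the change of normalisation alters the Gaussian measure of a box by $O(1/\log Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
Write $\epsilon_D=(t+u\sqrt D)/2$. Then $\mathrm{Cl}_D^+$ is the packet of trace $t$ and content $u$, and $\ell_t=2\log\epsilon_D$. By \eqref{siegel}, it is admissible if $t$ is large, $t\notin\cE$ and $u\le t^{\delta/2}$.

We have $u^2\mid(t-2)(t+2)$, and the greatest common divisor of the two factors divides $4$. If $u>t^{\delta/2}$, then one of $t\pm2$ is divisible by $k^2$ for some $k\gg t^{\delta/4}$. This happens for $O(Y^{1-\delta/4})$ values of $t\le Y+1$. Each $t$ arises from $O(Y^\vartheta)$ discriminants. This proves part 1.

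The reflection $x+iy\mapsto-x+iy$ shows that $P_f(J\gamma)=\epsilon(f)P_f(\gamma)$ (see \cite[Section 1]{CN}). So the character sum in \eqref{wald} vanishes when $\chi(J)\ne\epsilon(f)$. By orthogonality and Corollary \ref{var},
\begin{align*}
\frac1{h^+(D)}\sum_{\chi(J)=\epsilon(f)}L(f\otimes\theta_\chi,\tfrac12)&=\frac{c_f}{\sqrt D}\sum_{\gamma\in\mathrm{Cl}_D^+}P_f(\gamma)^2\\
&=\frac{c_fh^+(D)}{\sqrt D}\left(2\sigma_f^2\log\epsilon_D+O(\epsilon_D^{-\delta})\right).
\end{align*}
Part 2 now follows from \eqref{siegel}.

For these $D$, the sum of the central values is therefore $D^{1/2+o(1)}$. By the subconvexity theorem of Michel and Venkatesh \cite[Theorem 1.2]{MV10}, each term is $O(D^{1/2-\delta''})$ for some $\delta''>0$. Part 3 follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} V. Baladi and B. Vall\'ee, Euclidean algorithms are Gaussian, \emph{J. Number Theory} 110 (2005).

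\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, Generalization of Selberg's $\frac3{16}$ theorem and affine sieve, \emph{Acta Math.} 207 (2011).

\bibitem{CP} S. Cantrell and M. Pollicott, Comparison theorems for closed geodesics on negatively curved surfaces, \emph{Groups Geom. Dyn.} 16 (2022).

\bibitem{CV} E. Cesaratto and B. Vall\'ee, Gaussian behavior of quadratic irrationals, arXiv:1708.00051.

\bibitem{COU} L. Clozel, H. Oh and E. Ullmo, Hecke operators and equidistribution of Hecke points, \emph{Invent. Math.} 144 (2001).

\bibitem{CN} P. Constantinescu and A. C. Nordentoft, Non-vanishing of geodesic periods of automorphic forms, arXiv:2404.12982.

\bibitem{duke} W. Duke, Hyperbolic distribution problems and half-integral weight Maass forms, \emph{Invent. Math.} 92 (1988).

\bibitem{ELMV} M. Einsiedler, E. Lindenstrauss, P. Michel and A. Venkatesh, The distribution of closed geodesics on the modular surface, and Duke's theorem, \emph{Enseign. Math.} 58 (2012).

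\bibitem{HK} C. Heuberger and S. Kropf, Higher dimensional quasi-power theorem and Berry--Esseen inequality, \emph{Monatsh. Math.} 187 (2018).

\bibitem{hwang} H.-K. Hwang, On convergence rates in the central limit theorems for combinatorial structures, \emph{European J. Combin.} 19 (1998).

\bibitem{KL} T. Kim and J. Lee, Fixed denominator central limit theorems, arXiv:2612.32020.

\bibitem{KZ} A. Kontorovich and X. Zhang, On length sets of subarithmetic hyperbolic manifolds, arXiv:2201.10955.

\bibitem{lalley} S. Lalley, Distribution of periodic orbits of symbolic and Axiom A flows, \emph{Adv. in Appl. Math.} 8 (1987).

\bibitem{lubotzky} A. Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Birkh\"auser, 1994.

\bibitem{LS} W. Luo and P. Sarnak, Quantum variance for Hecke eigenforms, \emph{Ann. Sci. \'Ecole Norm. Sup.} 37 (2004).

\bibitem{MV07} P. Michel and A. Venkatesh, Heegner points and non-vanishing of Rankin/Selberg $L$-functions, \emph{Clay Math. Proc.} 7 (2007).

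\bibitem{MV10} P. Michel and A. Venkatesh, The subconvexity problem for $\mathrm{GL}_2$, \emph{Publ. Math. IH\'ES} 111 (2010).

\bibitem{PR} Y. Petridis and M. Risager, The distribution of values of the Poincar\'e pairing for hyperbolic Riemann surfaces, \emph{J. Reine Angew. Math.} 579 (2005).

\bibitem{popa} A. Popa, Central values of Rankin $L$-series over real quadratic fields, \emph{Compos. Math.} 142 (2006).

\bibitem{ratner} M. Ratner, The rate of mixing for geodesic and horocycle flows, \emph{Ergodic Theory Dynam. Systems} 7 (1987).

\bibitem{ruelle} D. Ruelle, An extension of the theory of Fredholm determinants, \emph{Publ. Math. IH\'ES} 72 (1990).

\bibitem{sarnak} P. Sarnak, Class numbers of indefinite binary quadratic forms, \emph{J. Number Theory} 15 (1982).

\bibitem{series} C. Series, The modular surface and continued fractions, \emph{J. London Math. Soc.} 31 (1985).

\bibitem{venkatesh} A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity, \emph{Ann. of Math.} 172 (2010).

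\end{thebibliography}

\end{document}
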